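# Rational cubic fourfolds and modular curves of genus zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a very general special cubic fourfold of discriminant $d$ is irrational unless $d\in\{14,26,38,42,62,78,98\}$. The first four cases are known to be rational. We also construct a rational and an irrational cubic fourfold with equivalent Kuznetsov components. Both results come from a new birational invariant: a point of an orthogonal modular variety, defined up to chains of rational curves.

## 1. Introduction

We work over $\mathbb C$. Let $X$ be a smooth cubic fourfold and $\mathcal A_X=\langle\mathcal O,\mathcal O(1),\mathcal O(2)\rangle^\perp\subset D^b(X)$. Kuznetsov [Ku] proposed to read rationality off $\mathcal A_X$. He conjectured that $X$ is rational exactly when $\mathcal A_X$ is the derived category of a K3 surface. By [Ha, AT, BL+], this condition means that $X$ lies in a Hassett divisor $\mathcal C_d$ with $d$ *admissible*: $d>6$ is even and not divisible by $4$, $9$ or an odd prime $\equiv2\bmod 3$. Thus
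$$d=14,\ 26,\ 38,\ 42,\ 62,\ 74,\ 78,\ 86,\ 98,\ 114,\dots$$

The best previous results are as follows.

* Cubics in $\mathcal C_{14},\mathcal C_{26},\mathcal C_{38},\mathcal C_{42}$ are rational (Fano, Russo–Staglianò [RS], and specialization [KT]).
* A very general cubic is irrational (Katzarkov–Kontsevich–Pantev–Yu [KKPY]). A rational cubic has an associated K3 surface (Guéré [Gu]).
* For all sufficiently large admissible $d$, a very general cubic in $\mathcal C_d$ is irrational (OpenAI [OA]). This disproves Kuznetsov's conjecture. The threshold is ineffective, so no particular admissible $d$ is settled.

We settle every discriminant but three.

**Theorem A.** *Suppose that $H^{2,2}(X,\mathbb Z)$ has rank $2$ and discriminant $d$, as it does for a very general $X\in\mathcal C_d$. If $X$ is rational, then*
$$d\in\{14,\ 26,\ 38,\ 42,\ 62,\ 78,\ 98\}.$$

In particular, Kuznetsov's conjecture fails for $d=74$. The cases $d=62,78,98$ remain open.

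**Theorem B.** *Let $X$ be as in the first sentence of Theorem A, with $d$ admissible and not in the list. Then every smooth cubic fourfold birational to $X$ is isomorphic to $X$.*

A very general $X\in\mathcal C_{182}$ has a non-isomorphic Fourier–Mukai partner [Pe]. So Theorem B disproves Huybrechts' conjecture [Hu] that Fourier–Mukai partners are birational. The next result shows that no property of $\mathcal A_X$ can characterize rationality. It also disproves the conjecture of Brooke–Frei–Marquand [BFM] that cubics with birational varieties of lines are birational.

**Theorem C.** *There are smooth cubic fourfolds $X,X'$ with $\mathcal A_X\simeq\mathcal A_{X'}$ and with birational varieties of lines, such that $X$ is rational and $X'$ is not.*

These results follow from a theorem about all cubics. Let $\Lambda_X$ be the Mukai lattice of $\mathcal A_X$ [AT]. It is the even unimodular overlattice of $A_2\oplus H^4_{\rm prim}(X,\mathbb Z)(-1)$, where $(-1)$ changes the sign of the form. Let $T$ be its transcendental lattice and $N=T^\perp$. Let $\widetilde O(N)$ be the group of isometries of $\Lambda_X$ fixing $T$ pointwise. Put
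$$\mathcal D=\{[p]\in\mathbb P(N_{\mathbb C}):(p,p)=0,\ (p,\bar p)>0\},\qquad M_X=\widetilde O(N)\backslash\mathcal D ,$$
and let $\overline M_X$ be the Baily–Borel compactification.

The two isotropic lines of $A_2\otimes\mathbb C$ are exchanged by a reflection, so they define one point of $M_X$, the *Gepner point*. A zero-dimensional cusp is *standard* if its isotropic vector lies in a unimodular hyperbolic plane in $N$.

**Theorem D.**
1. *If $X$ is rational, a chain of rational curves in $\overline M_X$ joins the Gepner point to a standard cusp.*
2. *If no rational curve of $\overline M_X$ passes through the Gepner point, then every smooth cubic fourfold birational to $X$ is isomorphic to $X$.*

**Method.** As in [KKPY], we follow a summand of the quantum connection through a weak factorization, using Iritani's blow-up theorem [I3, I4]. The new point is to follow its *Kähler period*. This requires an integral lattice in the summand, and it requires the period to stay in $\mathcal D$. We obtain both by proving that convergence, integrality of Stokes data and global $tt^*$-positivity are preserved by blowing up and down (Theorem 4.5). We do not use [Gu] or [OA].

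Compatibility of blow-ups with the $\widehat\Gamma$-lattice was anticipated by Iritani and in [KKPY]. Calculations close to Lemma 4.2 appear in [ShS]. The view of a cubic as a Gepner point comes from physics and from Toda's work on stability conditions.

## 2. Positivity

A *structure* $\mathcal E$ consists of:

* a holomorphic vector bundle on $\mathbb C_z$, with a connection having a pole of order $\le2$ at $0$;
* a flat symmetric pairing $\mathcal E_{-z}\times\mathcal E_z\to\mathbb C$, nondegenerate also at $0$;
* a flat real form over $\mathbb C^*$ on which the pairing is real.

This is a TERP structure of weight $0$ [He]. Write $U$ for the endomorphism of $\mathcal E_0$ such that $\nabla_{z\partial_z}=-U/z+\cdots$.

We call $\mathcal E$ *positive* (pure and polarized) if it has a *unitary frame*: a frame that is holomorphic on $|z|\le1$, real on $|z|=1$, and satisfies $(e_i(-z),e_j(z))=\delta_{ij}$. Equivalently, the bundle on $\mathbb P^1$ obtained by Schwarz reflection is trivial, and the pairing is positive definite on its real global sections.

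Positivity is an open condition. It passes to direct sums, tensor products and orthogonal summands. It is unchanged by twisting with $e^{-w/z}$. Such a twist multiplies the unitary coordinates of flat sections by $e^{-w/z-\bar wz}$.

Let $\mathcal E^\rho$ be the pull-back of $\mathcal E$ by $z\mapsto z/\rho$. We call $\mathcal E$ *totally positive* if $\mathcal E^\rho$ is positive for all $\rho\ge1$. On an interval of positivity we can choose unitary frames in which flat sections satisfy
$$z\partial_zs=(\rho U/z+Q-\rho zU^\dagger)s,\qquad \partial_\rho s=-(U/z+zU^\dagger)s, \tag{1}$$
with $Q$ Hermitian. Indeed, reality and the pole orders force this form, up to a term that is removed by an orthogonal change of frame. Compatibility of the two equations gives the Cecotti–Vafa equations
$$\rho\,\partial_\rho U=[Q,U],\qquad \partial_\rho Q=2\rho[U,U^\dagger].$$
For $f=\|U\|^2=\operatorname{tr}UU^\dagger$ they imply
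$$\partial_\rho\|Q\|^2=2\rho^2\partial_\rho f,\qquad (\rho\partial_\rho)^2f=4\|[Q,U]\|^2+4\rho^2\|[U,U^\dagger]\|^2. \tag{2}$$

**Lemma 2.1.** *Suppose that $\mathcal E^\rho$ is positive for $1\le\rho<R$.*

(a) *If $R<\infty$ and $\|U\|$ is bounded, then $\mathcal E^R$ is positive.*

(b) *If $R=\infty$, then $\|U\|$ is non-increasing.*

(c) *Suppose that $\|U\|\le M$ on $[1,\rho]$ and $\|Q(1)\|\le M$. For $|z|\le1$, parallel transport from $(1,z/|z|)$ to $(\rho,z)$ and its inverse have operator norm at most $e^{6M\rho/|z|}$.*

*Proof.* (a) The matrix $Q$ is bounded as well. At fixed $\zeta=z/\rho$, equations (1) give $\rho\partial_\rho s=(Q-2\rho^2\zeta U^\dagger)s$, which is holomorphic in $\zeta$. So the unitary frames converge to a unitary frame at $\rho=R$.

(b) The eigenvalues of $U$ are constant, and a nonzero nilpotent matrix is not normal. By compactness, $\|[U,U^\dagger]\|\ge cf$ when $f$ is large. Suppose that $\partial_\rho f>0$ somewhere. By (2), $f$ then increases to infinity and eventually satisfies $(\rho\partial_\rho)^2f\ge c^2f^2$. It therefore blows up at a finite $\rho$, a contradiction.

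(c) Integrating (2) by parts gives $\|Q(\rho)\|^2\le3M^2\rho^2$. Apply Grönwall's inequality to (1), first in $\rho$ on the unit circle and then radially in $z$. ∎

The next lemma is a Hartogs principle.

**Lemma 2.2.** *Consider a flat holomorphic family of positive structures (a variation of TERP structures) over a connected manifold. If total positivity holds on a nonempty open set, it holds everywhere.*

*Proof.* On a curve in the base of such a family, $U$ is holomorphic and commutes with the Higgs field $C$. The $tt^*$-equations [He, Theorem 2.19] give
$$\partial\bar\partial\|U\|^2=\|DU\|^2+\|[C^\dagger,U]\|^2\ge0.$$

It suffices to propagate total positivity from a closed disc $\Delta_0$ to the interior of a larger concentric disc $\Delta$. Let $\psi$ be the harmonic function on the annulus with $\psi=1$ on $\partial\Delta_0$ and $\psi=0$ on $\partial\Delta$. Let $M$ be the maximum of $\|U\|$ on $\Delta$ at $\rho=1$.

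Let $\mathcal S$ be the set of $m\geq0$ such that $\mathcal E_b^\rho$ is positive for all $b$ in the annulus and all $1\le\rho\le e^{m\psi(b)}$. It is an interval containing $0$, and it is open in $[0,\infty)$ by compactness.

Locally, $e^{m\psi}$ is the modulus of a holomorphic function. Rotating $z$ changes neither positivity nor norms. Hence $\|U(b,e^{m\psi(b)})\|^2$ is subharmonic for $m\in\mathcal S$. It is at most $M^2$ on both boundary circles, by Lemma 2.1(b), and therefore everywhere. By Lemma 2.1(a), $\mathcal S$ is closed. So $\mathcal S=[0,\infty)$. ∎

Let $\ell=e^{\pi i/4}\mathbb R$. Let $I^+$ be a sector slightly larger than $-3\pi/4\le\arg z\le\pi/4$, and let $I^-=-I^+$. A *link* from $\mathcal E$ to $\mathcal F$ is a flat real isomorphism $\Psi^+$ over $I^+$ whose asymptotic expansion at $0$ is an invertible power series preserving the pairings.

Given a link, $\Psi^-(z)=(\Psi^+(-z)^*)^{-1}$ has the same expansion on $I^-$, where $*$ is the adjoint for the pairings. The *jump* $J=\Psi^+(\Psi^-)^{-1}$ is a flat real automorphism of $\mathcal F$ along $\ell\setminus0$. It satisfies $J(-z)^*=J(z)$.

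**Lemma 2.3.** *Suppose that $\mathcal F$ is positive and that, in a unitary frame, $\|J-1\|\le\varepsilon\le\frac12$ on $\ell\cap\{|z|\le1\}$. Then $\mathcal E$ is positive. In suitable unitary frames,*
$$\|U_{\mathcal E}-U_{\mathcal F}\|=O\big(\varepsilon(1+\|U_{\mathcal F}\|+\|Q_{\mathcal F}\|)\big).$$

*Proof.* By reflection, the bound holds on the whole circle $\ell\cup\infty$. The reflected bundle of $\mathcal E$ is obtained from the trivial bundle by clutching with $J$ along this circle.

Clutching with $1+t(J-1)$, for $0\le t\le1$, gives bundles with a real structure and a nondegenerate pairing. They are trivial, since the corresponding Toeplitz operators are invertible by a Neumann series. The signature on real global sections is therefore constant in $t$, and it is positive at $t=0$.

The Neumann series also shows that the change of unitary frame is $1+O(\varepsilon)$ on compact sets away from $\ell$. Comparing connection matrices there gives the estimate. ∎

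We use two known results.

**(M) Mochizuki's theorem** ([Mo, §8], conjectured in [HS]). A totally positive structure is a mixed TERP structure. In particular it has *exponential type*: it is formally $\bigoplus_ue^{-u/z}\otimes\mathcal R_u$, where $u$ runs over the eigenvalues of $U$ and each $\mathcal R_u$ is regular singular. If $\mathcal R_u$ has trivial monodromy, the leading coefficients of its holomorphic sections define a pure Hodge filtration on its space of flat sections. The real structure here is induced by the Stokes decomposition below.

**(S) Stokes decompositions** ([Sa2, Ch. II], [GGI, §§2, 4], [SS]). Assume exponential type, and let $K_{\mathbb C}$ be the space of flat sections. For a general direction $\theta$, let $K_u^\theta$ consist of the $s$ such that $e^{u/z}s$ has moderate growth at $0$ in $|\arg z-\theta|\le\pi/2$. Then
$$K_{\mathbb C}=\bigoplus_uK_u^\theta,$$
and this decomposition is semiorthogonal for the form $(s(e^{-\pi i}z),s'(z))$.

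Changing $\theta$ changes the decomposition by mutations. These induce isometries of the summands that preserve asymptotic expansions. In a flat family with constant eigenvalue multiplicities, the summands are locally constant and the expansions vary holomorphically. If an eigenvalue splits under a small deformation, the new summands refine the old one.

## 3. Quantum connections

From now on varieties are smooth, projective and connected. They either have dimension at most $2$ or are rationally connected fourfolds. For such a variety $V$, of dimension $n$, write
$$H(V)=H^{\rm ev}(V,\mathbb C)=\mathsf H\oplus H_{\rm tr}.$$
Here $\mathsf H$ is spanned by the rational Hodge classes and $H_{\rm tr}$ is its orthogonal complement. Note that $H_{\rm tr}\subset H^n$.

For $\tau=\sum\tau_{2k}\in\mathsf H$, let $\star_\tau$ be the quantum product with Novikov variables set to $1$. Put $\mu=(\deg-n)/2$ and $U=\big(c_1+\sum(1-k)\tau_{2k}\big)\star_\tau$. The quantum connection is
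$$\nabla_a=\partial_a+z^{-1}a\star_\tau,\qquad \nabla_{z\partial_z}=z\partial_z-U/z+\mu .$$
Consider the following convergence condition.

**(C)** For $a\in\mathsf H$, the coefficients of $a\star_\tau$ in curve class $d$, as a series in $\tau_{\ge4}$, are $O(C^{\omega\cdot d})$ for some $C$ and some ample $\omega$.

By the dimension axiom, the degree in $\tau_{\ge4}$ is $O(\omega\cdot d)$. So (C) gives convergence on *large volume sets*. These are open sets of parameters $-t\omega+\tau'$, where $\omega$ ranges over a relatively compact convex set of ample classes, $\tau'$ over a convex set bounded modulo $i\,NS_{\mathbb R}$, and $t$ is sufficiently large.

Let $L(\tau,z)=e^{-\tau/z}+\cdots$ be the standard fundamental solution. Let $K(V)$ be topological $K^0$ modulo torsion, embedded in $H(V)$ by $\operatorname{ch}$. Its Euler form $\chi$ is unimodular. Put $\operatorname{Ch}=(2\pi i)^{\deg/2}\operatorname{ch}$. The $\widehat\Gamma$-framing [I1, KKP] is
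$$\Phi(\tau,z)\alpha=(2\pi)^{-n/2}L(\tau,z)z^{-\mu}z^{c_1}\big(\widehat\Gamma_V\operatorname{Ch}\alpha\big).$$
It identifies $K(V)_{\mathbb C}$ with the flat sections, and $\chi$ with the form in (S). Translating $\tau$ by $2\pi i\,c_1(\mathcal L)$ corresponds to tensoring with a line bundle.

The Hodge part $\mathsf H$, with this real form, is a structure $\mathcal E_\tau$. The component $\tau_0$ only twists it by an exponential. Homogeneity gives
$$\Phi(\rho\cdot\tau,z)=\rho^{-\mu}\Phi(\tau,z/\rho),\qquad \rho\cdot\tau=c_1\log\rho+\textstyle\sum\rho^{1-k}\tau_{2k}. \tag{3}$$

**Lemma 3.1** (Iritani [I2]). *If (C) holds, then $\mathcal E_\tau$ is positive at large volume.*

*Proof.* We recall the argument because we need the limit. We may take $\tau_0=0$ and $\tau'$ bounded. As $t\to\infty$, uniformly near $|z|=1$,
$$t^{-\mu}\Phi\, t^{\mu}\longrightarrow(2\pi)^{-n/2}e^{\omega/z}z^{-\mu}(2\pi i)^{\deg/2}. \tag{4}$$
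Call the limit the *model* of $(V,\omega)$.

For a curve with $\int\omega=1$, the sections $1$ and $z+2\omega$ are conjugate and pair to $2$, so the model is positive. In general the Lefschetz decomposition writes the model as a sum of symmetric powers of this one. The summand of a real primitive class $a\in\mathsf H^{2k}$ carries the sign of $(-1)^k\int\omega^{n-2k}a^2$. This sign is positive by the Hodge–Riemann relations. Finally, positivity is open. ∎

Call $\tau$ *generic* if $U$ has the maximal number of distinct eigenvalues. Call $V$ **good** if it satisfies (C) and, at large volume:

**(P)** $\mathcal E_\tau$ is totally positive;

**(I)** $K(V)=\bigoplus_u\big(K(V)\cap K_u^\theta\big)$ for generic $\tau$ and general $\theta$.

Condition (I) makes sense by (M), since on $H_{\rm tr}$ the framing is a constant multiple of $e^{-U/z}$.

**Propagation.** Consider a connected open set on which $\mathcal E_\tau$ is positive. By Lemma 2.2, (P) spreads from any nonempty open subset to the whole set. Then (I) spreads from one generic point to all, by (S). Indeed, the generic locus is connected, and mutations of a semiorthogonal decomposition of a unimodular lattice are integral.

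We also need known facts about $\mathbb P^m$. It satisfies (C) [I5]. For $\tau\in H^2$, its Stokes decomposition is given by a full exceptional collection [GGI, §5]. Moreover $\mathcal E_\tau$ is positive for *every* $\tau\in H^2$, by mirror symmetry with integral structures [I1] and Sabbah's theorem on tame Laurent polynomials [Sa1].

**Lemma 3.2.** *Points, $\mathbb P^1$, $\mathbb P^2$, $\mathbb P^4$, and curves and surfaces with nef canonical class are good.*

*Proof.* The case of a point is clear. For $\mathbb P^m$, choose a large volume point of $H^2$ at which $\theta=-\pi/4$ is general. For nearby $\tau$, the exceptional collection links $\mathcal E_\tau$ to a sum of positive structures of rank one. After rescaling, the jump is $1+O(e^{-c\rho})$, uniformly in $\tau$. Lemma 2.3 gives positivity for $\rho\ge\rho_1$, and openness gives it for $1\le\rho\le\rho_1$. Now propagate.

If $K_V$ is nef and $n\le2$, the quantum product is classical. So (C) holds, and (I) holds because $U$ has one eigenvalue. Up to real factors and an exponential twist, the framing is
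$$e^{-\tau_4/z}e^{\omega'/z}z^{-\mu}(2\pi i)^{\deg/2},\qquad\omega'=-\operatorname{Re}\tau_2-\gamma c_1,$$
where $\gamma$ is Euler's constant. For a curve this is a model. For a surface it is the sum of a positive primitive part and a rank three structure depending only on $\int\tau_4/\int\omega'^2$. The latter is positive when this ratio is small. Rescaling adds $(\log\rho)K_V$ to $\omega'$ and divides $\tau_4$ by $\rho$, so (P) holds. ∎

## 4. Blow-ups

Let $\varphi:W\to Y$ be the blow-up along $Z$, of codimension $r\in\{2,3,4\}$. Let $j:E\to W$ be the exceptional divisor, $\pi:E\to Z$ its projection, and $h=-[E]$. Let $\delta_i$ be the Chern roots of the normal bundle, and $\nu=\sum\delta_i$. We often omit pull-backs.

Fix $q>0$ and put
$$\lambda_k=\big(qe^{-(2k+1)\pi i}\big)^{1/(r-1)},\qquad w_k=(r-1)\lambda_k .$$
Here $k$ runs over $\{0\}$, $\{-1,0\}$ or $\{-1,0,1\}$, for $r=2,3,4$ respectively. Thus $-\pi\le\arg\lambda_k\le\pi/2$.

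Choose integral ample classes $\omega_i$ forming a basis of $NS(Y)_{\mathbb Q}$. Put $\omega=\sum\omega_i$ and $\vartheta=\sum\omega_i\log y_i$. On $W$ we use the parameter
$$\tau_W=\vartheta+h\log q+\beta,\qquad\beta\in\mathsf H(W),$$
and we write $b=(y,\beta)$.

**Theorem 4.1** (Iritani [I3, Theorem 5.18], [I4]). *There are formal series with values in Hodge classes*
$$\tau_Y=\vartheta+\sigma_Y(b),\qquad\tau_k=\vartheta-\nu\log\lambda_k+w_k+\sigma_k(b),$$
*such that $b\mapsto(y,\sigma_Y,(\sigma_k))$ is a formal isomorphism. There is also an isomorphism*
$$\Psi:H(W)\to H(Y)\oplus\textstyle\bigoplus_kH(Z)$$
*over $\mathbb C[[z]][[b]]$ that intertwines the pairings and the quantum connections, including the $q$-direction. These data are homogeneous. At $b=0$ and $z=1$, as series at $q=\infty$, we have $\sigma_Y=O(q^{-1})$ and $\sigma_k=O(\lambda_k^{-1})$. Moreover, for $0\le l\le r-2$,*
$$\begin{aligned}\Psi_Y(\varphi^*a)&=a+O(q^{-1}),&\Psi_Y(j_*(h^l\gamma))&=O(q^{-1}),\\ \Psi_k(\varphi^*a)&=O(\lambda_k^{-r/2}),&\Psi_k(j_*(h^l\gamma))&=\tfrac{i}{\sqrt{r-1}}\lambda_k^{l+1-r/2}\big(\gamma+O(\lambda_k^{-1})\big).\end{aligned}\tag{5}$$

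Iritani's $\lambda_k$ is the negative of ours. His indices are $0,\dots,r-2$, which amounts to a different choice of the branches $\log\lambda_k$.

We use the subscript "sp" for the direct sum on the right. Write
$$\Phi_W=S_W\,e^{-\vartheta/z}\Phi_W^\circ,\qquad\Phi_{\rm sp}=S_{\rm sp}\,e^{-\vartheta/z}\Phi^\circ_{\rm sp}.$$
Here $\Phi^\circ$ is independent of $b$, and $S\in1+z^{-1}\mathrm{End}[z^{-1}][[b]]$ equals $1$ at $b=0$. With $\Psi^\circ=\Psi|_{b=0}$ we have
$$S_{\rm sp}=\Psi\,S_W\,(\Psi^\circ)^{-1}. \tag{6}$$
By uniqueness of formal Birkhoff factorization, either $S$, together with $\Psi^\circ$, determines the other $S$ and $\Psi$. The coordinates on each side are recovered from the $z^{-1}$-coefficient of $S\cdot1$ [I3, §5.8].

The blow-up formula in $K$-theory gives an isomorphism of integral Hodge structures $g:K(W)\to K(Y)\oplus\bigoplus_kK(Z)$. It sends $\varphi^*\alpha$ to $\alpha$, and it sends $j_*(\pi^*\alpha\otimes\mathcal O(kh))$ to $-\alpha$ in the $k$-th copy. It commutes with $\omega$.

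**Lemma 4.2.** *The map $\Psi_0^+=\Phi^\circ_{\rm sp}\,g\,(\Phi_W^\circ)^{-1}$ has asymptotic expansion $\Psi^\circ$ on $I^+$.*

*Proof.* At $b=0$ only contracted curves contribute. Their two-point virtual class in degree $e$ has dimension $n-1+e(r-1)$. It maps to $E\times_ZE$, which has dimension $n+r-2$. So only lines contribute, and
$$h\star=h+qR,\qquad R=j_*\pi^*\pi_*j^*.$$
By homogeneity we may put $z=1$ and let $q$ be complex. We must solve $(q\partial_q+h+qR)s=0$.

Put $F(v)=\prod_i\Gamma(1+v+\delta_i)$ and
$$A(v)=F(v)\Gamma(-v),\qquad B_k(v)=A(v)(1-e^{2\pi iv})e^{2\pi ikv}=2\pi i\,e^{(2k+1)\pi iv}\frac{F(v)}{\Gamma(1+v)}.$$
For $G=A$ or $B_k$, and $\gamma\in H(Z)$, define
$$\mathcal I_G(\gamma)=\frac1{2\pi i}\int q^{-v}\,j_*\Big(\frac{G(v)\gamma}{v-h}\Big)dv.$$
The contour goes counterclockwise around $(-\infty,0]$ and crosses the real axis at $1/2$.

We have $-vG(v)=\prod(v+\delta_i)\,G(v-1)$ and $\pi_*\frac{-h}{v-h}=\frac{-v}{\prod(v+\delta_i)}$. Shifting the contour by $1$ therefore gives
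$$(q\partial_q+h+qR)\,\mathcal I_G(\gamma)=-j_*\big(\gamma\operatorname{Res}_{v=0}G\big).$$
Hence $\mathcal I_{B_k}(\gamma)$ and $\varphi^*a+\mathcal I_A(a|_Z/F(0))$ are solutions.

Their leading terms as $q\to0$ are given by the residue at $0$. They are
$$q^{-h}j_*(B_k(h)\gamma)\qquad\text{and}\qquad q^{-h}\Big(1+j_*\frac{F(h)\Gamma(1-h)/F(0)-1}{-h}\Big)\varphi^*a.$$
The bracket equals $\widehat\Gamma_W/\varphi^*\widehat\Gamma_Y$, by Porteous' blow-up formula [Fu, §15.4]. By Riemann–Roch,
$$j_*\big(B_k(h)\widehat\Gamma_Z\operatorname{Ch}\alpha\big)=\widehat\Gamma_W\operatorname{Ch}j_*(\pi^*\alpha\otimes\mathcal O(kh)).$$
Take $a=\widehat\Gamma_Y\operatorname{Ch}\alpha$ and $\gamma=\widehat\Gamma_Z\operatorname{Ch}\alpha$. Our solutions are then $(2\pi)^{n/2}\Phi_W^\circ$ of the classes used to define $g$.

Now let $q\to\infty$. For $|\arg q|<(r+1)\pi/2$, the contour of $\mathcal I_A$ can be made vertical and moved to the right. This gives an asymptotic series in $q^{-1}$ with no constant term.

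The coefficients of $\mathcal I_{B_k}$ are Meijer functions $G^{m,0}_{m-r+1,m}$. Barnes' expansion [Lu, §5.7] is valid at least for $|\arg\lambda_k|<4\pi/3$, and gives
$$\mathcal I_{B_k}(\gamma)\sim\frac{i(2\pi)^{r/2}}{\sqrt{r-1}}\,e^{-w_k}\sum_{l\ge0}\lambda_k^{r/2-l-1}j_*\big(h^l\lambda_k^{\nu}\gamma\,(1+O(\lambda_k^{-1}))\big).$$
Restoring $z$ replaces $q$ by $q/z^{r-1}$ and $\lambda_k$ by $\lambda_k/z$. On $-3\pi/4\le\arg z\le\pi/4$, their arguments have modulus at most $3\pi(r-1)/4$ and $5\pi/4$ respectively. So both expansions hold on $I^+$.

The map $\Psi^\circ$ sends each expansion to a formal solution of the split equation. This solution lies in the summand with the same exponential factor, and it is determined by its leading term. By (5), the leading terms are $a$ and $-(2\pi)^{r/2}e^{-w_k}\lambda_k^\nu\gamma$. These are the leading terms of $(2\pi)^{n/2}\Phi^\circ_{\rm sp}g$. ∎

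On each ray of $\ell$, the jump of $\Psi_0^+$ is $\Phi_{\rm sp}^\circ\Sigma(\Phi_{\rm sp}^\circ)^{-1}$. The constant matrix $\Sigma$ depends only on $g$ and the Euler forms, and it commutes with $\omega$.

Give the $Y$-block the exponent $w=0$. The numbers $\operatorname{Re}(w/z)$ of the different blocks are distinct on $\ell$, and the jump is asymptotic to $1$. So $\Sigma-1$ has nonzero blocks only where $e^{-(w-w')/z}$ decays. In particular, the jump is $1+O(e^{-c/|z|})$ near $\ell$.

**Proposition 4.3.** *Condition (C) holds for $W$ if and only if it holds for $Y$ and $Z$. In that case $\sigma_Y$ and $\sigma_k$ converge, and for small $b$ the map*
$$\Psi^+=\Phi_{\rm sp}\,g\,\Phi_W^{-1}$$
*is a link with expansion $\Psi$ and jump $\Phi_{\rm sp}\Sigma\Phi_{\rm sp}^{-1}$.*

*Proof.* On each side, in its own coordinates, (C) is equivalent to convergence of the connection near the base point. This follows from coefficient estimates:

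* For $Y$ and $Z$, the coefficient of $y^d$ is a Laurent polynomial of degree $O(\omega\cdot d)$ in $\tau_{\ge4}$ and the exponentiated divisor coordinates. A bound on a ball then bounds its coefficients, up to a factor $C^{\omega\cdot d}$.
* For $W$, the dimension axiom determines the exponent of $q$ from the other exponents.

Convergence of the connection is in turn equivalent to convergence of $S$, because the poles in $y$ are logarithmic with nilpotent residues.

Suppose that $S=S_W$ converges. The argument in the other direction is the same. We first claim that for every $\epsilon>0$,
$$\|S^{\pm1}\|=O(e^{\epsilon/|z|})\quad\text{for $b$ sufficiently small.} \tag{7}$$
Along the segment $xb$, $0\le x\le1$, the matrix $Sx^{-\omega/z}$ solves $x\partial_xX=-P(x)X/z$, where $P=\omega+O(x|b|)$. Since $\omega$ is nilpotent, Picard iteration bounds $S^{\pm1}$ for $x\le|z|^m$, with $m$ large and fixed. Conjugation by $(x|b|)^{\mu/5}$ makes $P$ of size $O((x|b|)^{1/5})$. Grönwall's inequality on $[|z|^m,1]$ then gives the bound $O\big(|z|^{-C}e^{C|b|^{1/5}/|z|}\big)$ on each small sphere in $b$. The maximum principle gives (7).

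Put $G^\pm=\Psi_0^\pm S(\Psi_0^\pm)^{-1}$. We seek matrices $X^\pm$ on the two halves of the unit disc cut by $\ell$, and $X^\infty$ outside the disc, with $X^\infty(\infty)=1$ and
$$X^+G^+=X^-G^-\ \text{ on the diameter},\qquad X^\infty=X^\pm G^\pm\ \text{ on the arcs}.$$
The jumps of this Riemann–Hilbert problem are holomorphic in $b$, equal to $1$ at $b=0$, and consistent at the two triple points. By (7) and the decay of the jump of $\Psi_0^+$, they are $1+O(e^{-c'/|z|})$ at $0$, uniformly in $b$.

By the small-norm theorem [FIKN, Ch. 8], the problem has an invertible solution for small $b$, holomorphic in $b$. The matrices $X^\pm$ have a common invertible expansion $\widehat X$ at $0$, valid slightly beyond $\ell$.

The matrices $X^\pm G^\pm$ continue $X^\infty$ to $\mathbb P^1\setminus0$. The Taylor coefficients of $X^\infty$ in $b$ have moderate growth at $0$, so they are polynomials in $z^{-1}$. Thus $X^\infty=(\widehat X\Psi^\circ)S(\Psi^\circ)^{-1}$ is a factorization of the form (6). By uniqueness, $X^\infty=S_{\rm sp}$ and $\widehat X\Psi^\circ=\Psi$.

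Hence $S_{\rm sp}$ and the coordinate change converge. Finally, $\Psi^+=S_{\rm sp}\Psi_0^+S^{-1}=X^+\Psi_0^+$ has expansion $\Psi$. ∎

Next we connect these parameters to the large volume sets of $W$.

**Lemma 4.4.** *Assume (C) for $W$. Fix $q_0>0$, and $\epsilon>0$ such that $\omega+2\epsilon h$ is ample. For $t$ large, the structure of $W$ at $-t\omega+h\log q$ is positive for all $e^{-\epsilon t}\le q\le q_0$.*

*Proof.* Write $q=e^{-s}$ and consider a sequence with $t\to\infty$. After passing to a subsequence, there are three cases.

*Case 1: $s/t$ has a positive limit.* Lemma 3.1 applies.

*Case 2: $s$ converges.* Write $H(W)=H(Y)\oplus\bigoplus_{l=0}^{r-2}j_*(h^lH(Z))$. Let $\mathsf w$ act by $\mu_Y$ on the first summand and by $\mu_Z$ on the others. This grading splits the weight filtration of $\omega$.

Conjugate the framing by the real operator $t^{-\mathsf w}$. Non-contracted curves contribute $O(e^{-ct})$, and $e^{t\omega/z}$ becomes $e^{\omega/z}$. Operators commuting with $\omega$ converge to their graded parts, and so does the pairing.

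On the first summand we obtain the model of $Y$. Identify the remaining summands with $H(Z)\otimes H(\mathbb P^{r-2})$. There the graded parts are as follows.

* The operator $h+qR$ is quantum multiplication on $\mathbb P^{r-2}$ with parameter $-q$.
* The class $c_1(W)$ acts by $(r-1)h$.
* The class $\widehat\Gamma_W$ acts by $\Gamma(1+h)^{r}\Gamma(1-h)=\widehat\Gamma_{\mathbb P^{r-2}}\cdot\pi h/\sin\pi h$.

The factors $\pi h/\sin\pi h$ and $e^{\pi ih}$ (from $\log(-q)$) preserve the real form. The extra factor $2\pi i$ coming from $j_*$ compensates for the sign $-1$ in the pairing.

So the limit is the model of $Y$, plus the model of $Z$ tensored with a small quantum structure of $\mathbb P^{r-2}$. For $r=2$ the last factor is an exponential twist. This limit is positive.

*Case 3: $s\to\infty$ and $s/t\to0$.* Conjugate by $(t/s)^{-\mathsf w}s^{-\mu}$. The contracted curves contribute $O(e^{-s})$ and commute with $\omega$, so their contribution tends to zero. The limit is as in Case 2, with $\mathbb P^{r-2}$ replaced by its model. It is positive.

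The lemma follows by openness. ∎

**Theorem 4.5.** *$W$ is good if and only if $Y$ and $Z$ are good.*

*Proof.* By Proposition 4.3 we may assume (C) for all three. Take $y_i=e^{-t}$ and $\beta$ small. We choose $q$ large first, and then $t$ large. By Lemma 4.4 and propagation, it suffices to compare (P) and (I) at such points. They form open sets of parameters for each of $W$, $Y$ and $Z$.

Let $\mathcal E'$ be the split structure with the twists $e^{-w_k/z}$ removed, and let $U',Q'$ be its matrices. By (4), as $t\to\infty$ it converges to a sum of models that is independent of $q$, up to small exponential twists. Since $\Sigma$ commutes with $\omega$, it preserves the weight filtration, so $t^{-\mu}\Sigma t^\mu$ converges too. Hence at $\rho=1$ and $|z|=1$, the unitary norms of $U'$, $Q'$ and $\Sigma$ are bounded independently of $q$, once $t$ is large.

Let $[1,R)$ be the maximal interval on which $\mathcal E'^\rho$ is positive and $\|U'(\rho)\|^2<\|U'(1)\|^2+1$. By Lemma 2.1(c), the jump of the rescaled link satisfies
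$$\|J-1\|\le C\exp\big((C-cq^{1/(r-1)})\rho\big)\qquad(1\le\rho<R),$$
with $C$ and $c>0$ independent of $q$. For $q$ large, Lemma 2.3 shows that $\mathcal E_W^\rho$ is positive on $[1,R)$ and that
$$\big|\,\|U_W(\rho)\|^2-\|U'(\rho)\|^2-\kappa\,\big|<\tfrac14. \tag{8}$$
Here $\kappa$ accounts for the scalar shifts $w_k$. It is independent of $\rho$, because the traces of the blocks of $U'$ are constant.

If $\mathcal E'$ is totally positive, then $R=\infty$ by Lemma 2.1(b). So $\mathcal E_W$ is totally positive.

Conversely, suppose that $\mathcal E_W$ is totally positive. Lemma 2.1(b) and (8) give $\|U'(\rho)\|^2<\|U'(1)\|^2+\frac12$ on $[1,R)$. By Lemma 2.1(a) and openness, $R=\infty$. So $\mathcal E'$ is totally positive.

Finally, $\Psi^+$ and its inverse are bounded near $0$ in $I^+$. For $\theta$ near $-\pi/4$, the integral isomorphism $g$ therefore identifies the Stokes decompositions. So (I) is equivalent on the two sides. ∎

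**Corollary 4.6.** *All varieties of dimension at most $2$ are good. Goodness is a birational invariant of rationally connected fourfolds.*

*Proof.* By Lemma 3.2 and Theorem 4.5, the first claim reduces to finding one good ruled surface over each curve $C$ of positive genus.

Choose $C\subset S\subset\mathbb P^3\subset\mathbb P^4$, with $S$ smooth of large degree. Blowing up $C$ and then the strict transform of $S$ gives a good fourfold, namely the blow-up of the ideal $I_CI_S$. It is also the blow-up of $\mathrm{Bl}_S\mathbb P^4$ along the preimage of $C$. That preimage is a $\mathbb P^1$-bundle over $C$, and it is good by Theorem 4.5.

The second claim follows from weak factorization [AKMW]. ∎

## 5. The Kähler period

Let $V$ be good and $\tau$ generic. Each lattice $\Lambda=K(V)\cap K_u^\theta$ is a sub-Hodge structure, because the connection commutes with the Hodge group. We give it the form $(\ ,\ )=-\chi$.

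The transcendental part $T=\Lambda\cap H_{\rm tr}$ is cut out by a generalized eigenspace of $U$. It is therefore independent of $\theta$. It is also locally constant in $\tau$ by (S), and it is fixed by tensoring with line bundles.

If $T\ne0$, we call $\Lambda$ a *piece* of $V$. A piece is labelled by $T$. Any loop in $(\tau,\theta)$, with $\tau$ taken modulo $2\pi i\,NS(V)$, thus acts on it by an isometry fixing $T$ pointwise.

A piece has *K3 type* if it satisfies two conditions. First, it is a symmetric even unimodular lattice of signature $(4,20)$ with $h^{2,0}=1$. Second, for $\tau$ in a nonempty open set,
$$e^{u/z}\Phi(\tau,z)\alpha=z^{-1}(\alpha,p)\,v+O(1)\qquad(\alpha\in\Lambda), \tag{9}$$
where $v\ne0$ and $[p]\in\mathcal D$. Here $N=T^\perp\subset\Lambda$, and $\mathcal D$, $M$, $\overline M$ are defined as in the introduction.

**Example.** Let $S$ be a K3 surface. Then $K(S)$ is a piece of K3 type, and the formula for $\Phi$ shows that $p$ has Mukai vector $\exp(\tau_2/2\pi i)$. At large volume, $[p]$ tends to the standard cusp given by the class of a point.

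**Lemma 5.1.** *For a piece of K3 type, $[p]$ defines a locally liftable holomorphic map from the generic locus to $M$. It is independent of $\tau_0$, and it is invariant under $2\pi i\,NS(V)$ and under the rescaling (3).*

*Proof.* By (S) and analytic continuation, (9) holds with $p\in N_{\mathbb C}$ isotropic, outside the analytic set where the polar coefficient vanishes.

At such a point, $\mathcal R_u$ has trivial monodromy, since $\chi$ is symmetric on $\Lambda$. Its formal sections form a self-dual lattice $\mathcal L\subset N_{\mathbb C}((z))$. By (9), $\mathcal L$ contains $p^\perp+zN_{\mathbb C}[[z]]$ but does not contain $N_{\mathbb C}$.

By duality, the leading coefficients of order $-1$ span $\mathbb Cp$, and those of order $0$ span $p^\perp$. By (P) and (M), the flag $\mathbb Cp\subset p^\perp\subset N_{\mathbb C}$ is a pure Hodge filtration. Hence $(p,\bar p)\ne0$, and by connectedness $(p,\bar p)>0$.

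The components of $\mathcal D$ are bounded convex domains, so the map extends across the analytic set. The monodromy lies in $\widetilde O(N)$. The invariance statements follow from (3) and (S). ∎

An *arc* is a family $\tau(x)=\omega\log x+\tau'(x)$, where $\omega$ is integral and ample, $\tau'$ is holomorphic at $0$, and $\tau(x)$ is generic for small $x\neq0$. Write $\sim$ for connectedness by chains of rational curves in $\overline M$.

**Lemma 5.2.** *Along any arc, the period has a limit in $\overline M$. All these limits lie in a single $\sim$-class, which we denote $c(V,T)$.*

*Proof.* Substitute $x\mapsto x^m$ with $m$ large, rescale by $\rho=x^{-1}$, and drop $\tau_0$. This gives an arc with the same periods and with $\tau'_{\ge4}(0)=0$.

For a basis of integral ample classes $\omega_i$, write $\tau=\sum\omega_i\log y_i+\tau_{\ge4}$. Then $(y,\tau_{\geq4})$ ranges over a small polydisc. After a further substitution, every arc with $\omega$ in the interior of the cone spanned by the $\omega_i$ is a curve through the origin of this polydisc.

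The period map is defined outside a divisor. Make this divisor normal crossing by blowing up smooth centres. By Borel's extension theorem [Bo], the period map extends to the blow-up, with values in $\overline M$. The fibre over the origin is rationally chain connected. This proves the claim for one cone.

Any two ample classes are joined by a chain of overlapping such cones, and the lemma follows. ∎

**Proposition 5.3.** *Let $W=\mathrm{Bl}_ZY$ be good. The map $g$ identifies the pieces of $W$ with the pieces of $Y$ and $Z$, as Hodge lattices. It preserves K3 type and the class $c$.*

*Proof.* For small $b$, the spectra of the different blocks are disjoint. The link of Proposition 4.3 therefore identifies the summands, their pairings, and condition (9). In particular it identifies the periods.

Take a general line $b(x)$ through $0$. Then $\tau_Y(b(x))$ and $\tau_k(b(x))$ are arcs. On $W$, substitute $x\mapsto x^m$ and rescale by $\rho=x$. For $m$ large this gives an arc, because
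$$m\omega+c_1(W)=\varphi^*(m\omega+c_1(Y))+(r-1)h$$
is ample. The periods along these arcs agree, and so do their limits. ∎

In particular, a piece of a surface is the lattice $K(S)$ of its minimal model $S$, which has $p_g>0$. If $\chi$ is symmetric on it, then $c_1(S)$ is numerically trivial. If moreover its rank is at least $21$, then $S$ is a K3 surface. In that case $c$ contains a standard cusp, by the Example.

## 6. Cubic fourfolds

**Proposition 6.1.** *Every smooth cubic fourfold $X$ is good. It has exactly one piece. This piece has K3 type and is Hodge isometric to $\Lambda_X$, and its class $c$ contains the Gepner point.*

*Proof.* Let $\eta$ be the hyperplane class and $P=H^4_{\rm prim}(X,\mathbb Z)$. Gromov–Witten invariants are deformation invariant. They are invariant under $O(P_{\mathbb C})$, the Zariski closure of the monodromy group [Be1]. So the potential depends on the primitive component $t$ of $\tau$ only through $(t,t)$.

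Let $\tau^*=\eta\log q$ with $q$ small. By [Gi], we have $\eta\star P=0$ there. The ambient part of the connection is governed by the operator
$$D^5-3x(3D+1)(3D+2),\qquad D=x\partial_x,\quad x=-q/z^3,$$
acting on $z^2(s,1)$. Thus $U$ has three simple nonzero eigenvalues, and the eigenvalue $0$ with multiplicity $24$.

The formal solutions for the eigenvalue $0$ are the constants in $P_{\mathbb C}$ and two series beginning with $x^{-1/3}$ and $x^{-2/3}$. All of them are single-valued in $z$. So $\chi$ is symmetric on $K_0^\theta(\tau^*)$.

*The Fermat cubic.* The Fermat cubic $X_0$ contains two disjoint planes, so it is rational. It is therefore good, by Corollary 4.6. Its primitive Hodge classes have the maximal rank $20$ [Be2].

Take a general $\tau\in\mathsf H(X_0)$ near $\tau^*$. By symmetry under $O(t^\perp)$, the operator $U$ is a scalar on $t^\perp\subset P_{\mathbb C}$. So the piece containing $T(X_0)$ has rank at least $21$. It lies in $K_0^\theta(\tau^*)$, so its form is symmetric.

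Follow this piece along a weak factorization to $\mathbb P^4$, which has no pieces. At some step it passes to a surface. By the remark after Proposition 5.3, it is the lattice of a K3 surface. So it has rank $24$ and K3 type.

*An arbitrary cubic.* By $O(P_{\mathbb C})$-invariance, (C) for $X_0$ gives convergence in all even directions, and hence (C) for $X$.

An element of $O(P_{\mathbb R})$ maps the real primitive Hodge classes of $X$ into those of $X_0$. It exhibits each $\mathcal E_\tau(X)$ as an orthogonal summand of a structure of $X_0$. This gives (P).

The $O(P_{\mathbb C})$-orbit of $\mathsf H(X_0)$ is the whole cohomology. So the eigenvalue multiplicities are $(24,1,1,1)$ near $\tau^*$ in all directions. In particular, $\tau^*$ is generic for every cubic. The Stokes decomposition at $\tau^*$ does not depend on the cubic, which gives (I). For the same reason, (9) holds near $\tau^*$ with $p$ isotropic.

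The lattice $\Lambda=K(X)\cap K_0^\theta(\tau^*)$ is thus even unimodular of signature $(4,20)$. It contains $K(X)\cap P_{\mathbb Q}\cong P(-1)$ primitively [AT, §2]. The complement is even, positive definite, of rank $2$ and discriminant $3$, so it is $A_2$. Hence $\Lambda\cong\Lambda_X$.

At $\tau^*$, the solution beginning with $x^{-1/3}$ has a pole in $z$, while the solutions in $P_{\mathbb C}$ do not. So $p$ is a nonzero isotropic vector of $A_2\otimes\mathbb C$. For nearby $\tau\in\mathsf H(X)$, the symmetry acting by $-1$ on $H_{\rm tr}$ preserves $[p]$. By continuity, $[p]\in\mathcal D$.

The piece therefore has K3 type, and its period along the arc $\eta\log x$ is the Gepner point. ∎

**Proof of Theorem D.** Let $X'$ be $\mathbb P^4$ or a smooth cubic, birational to $X$. All varieties in a weak factorization are good. By Proposition 5.3 we can follow the piece of $X$, and its class $c$, through the factorization. There are two possibilities.

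If the piece passes to the centre of a blow-down, then $c$ contains a standard cusp as well as the Gepner point. This must happen when $X'=\mathbb P^4$, which proves (1).

Otherwise it arrives at the piece of the cubic $X'$. Under the hypothesis of (2), this is the only possibility, and the two Gepner points coincide. So there is a Hodge isometry $\Lambda_X\cong\Lambda_{X'}$ taking $[p]$ to $[p']$. It identifies the sublattices $A_2=\Lambda\cap(\mathbb Cp+\mathbb C\bar p)$, and hence the primitive cohomologies. The Torelli theorem [Vo] gives $X\cong X'$. ∎

## 7. Applications

**Proof of Theorems A and B.** Here $N$ has signature $(2,1)$, and its discriminant has absolute value $d$. A standard cusp exists exactly when $N$ contains a unimodular hyperbolic plane. This happens exactly when $d$ is admissible [AT, Theorem 3.1].

In that case $N$ is the sum of a hyperbolic plane and $\langle2n\rangle$, where $n=d/2$. By [Do, Theorem 7.1], $\overline M_X$ is the Fricke modular curve $X_0(n)/w_n$.

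Suppose that this curve has genus zero. Then either $X_0(n)$ has genus at most $1$, or $w_n$ is its hyperelliptic involution. The first alternative means
$$n\le21\quad\text{or}\quad n\in\{24,25,27,32,36,49\}.$$
By Ogg [Og], the second means
$$n\in\{23,26,29,31,35,39,41,47,50,59,71\}.$$
Among these values, $2n$ is admissible only for $n=7,13,19,21,31,39,49$.

For every other admissible $d$, the curve $\overline M_X$ has positive genus. Both theorems now follow from Theorem D. ∎

**Proof of Theorem C.** *The lattices.* Let $\mathfrak o=\mathbb Z[\zeta_3]$ and $\mathsf L=\mathrm{End}_{\mathbb Z}(\mathfrak o)$, with $(m,m)=-2\det m$. This lattice is even unimodular of signature $(2,2)$. The antilinear maps form a copy of $A_2$, and its complement consists of the linear maps $\mathfrak o$. Complex conjugation $\mathsf c$ is a root of this $A_2$.

Let $l$ be a large prime. For $\phi\in\mathfrak o$ with $|\phi|^2\equiv7\bmod l$, put
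$$N_\phi=\{m\in\mathsf L:(m,\phi)\equiv0\bmod l\}\supset A_2.$$
Let $\phi_0=2-\zeta_3$, which has norm $7$. Choose $\phi$ so that no $a\in\mathfrak o$ with $0<|a|^2\le71$ is congruent modulo $l$ to an integer multiple of $\phi$ or of $\sqrt{-3}\,\phi$. This is possible, since there are at least $l-1$ residues $\phi$ and each $a$ excludes at most four.

Modulo $l$, the matrices $\mathsf c\phi_0$ and $\mathsf c\phi$ both have trace $0$ and determinant $-7$. So they are conjugate modulo $l$ by some $\gamma\in SL_2(\mathbb Z)$. The map $m\mapsto\mathsf c\gamma\mathsf c\,m\,\gamma^{-1}$ is then an isometry $N_{\phi_0}\cong N_\phi$ fixing $\mathsf c$. We obtain one lattice $N$ with two copies of $A_2$ that share a root.

*The cubics.* Embed $N$ primitively in the Mukai lattice, and choose a very general K3 period on $T=N^\perp$. Neither copy of $A_2$ is orthogonal to a vector of $N$ of square $-2$ or $-6$. For $\phi$ this holds by our choice. For $\phi_0$ it holds when $l$ is large, because the nonzero elements of $\mathfrak o$ orthogonal to $\phi_0$ have norm at least $21$.

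By the theorem of Laza and Looijenga on the image of the period map [La, Lo], the two copies define smooth cubics: $X$ for $\phi_0$ and $X'$ for $\phi$.

The lattice $\phi_0^\perp\subset\mathsf L$ is primitive in $N_{\phi_0}$, contains $A_2$, and has discriminant $14$. So $X\in\mathcal C_{14}$, and $X$ is rational.

By [BL+, Corollary 29.7], both Kuznetsov components are derived categories of K3 surfaces. They are equivalent by Orlov's derived Torelli theorem [Or]. The second cohomology of each variety of lines is the Hodge lattice $\mathsf c^\perp$ [Ad]. So these varieties are birational, by the Torelli theorem for $K3^{[2]}$-type [Ma, §9].

*Irrationality of $X'$.* The discriminant group of $N_\phi$ is cyclic of order $l^2$, generated by $\phi/l$. The group $\widetilde O(N_\phi)$ preserves the overlattice $\mathsf L$. Its intersection with $SO^+(\mathsf L)=SL_2(\mathbb Z)^2/\pm1$ is the stabilizer of $\phi$ modulo $l$.

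Let $Z(l)$ be the compactified moduli surface of pairs of elliptic curves with an isomorphism of their $l$-torsion, taken up to scalar. Then $\overline M_{X'}$ is the quotient of a component of $Z(l)$ by a group of order at most $2$. The Gepner point is the image of $(\mathbb C/\mathfrak o,\mathbb C/\mathfrak o,\phi)$.

Suppose that a rational curve passes through the Gepner point. It lifts to a curve of gonality at most $2$ through this point of $Z(l)$. By Bakker–Tsimerman [BT], for $l$ large every such curve is a Hecke curve. That is, it is birational to some $X_0(m)$, and along it the isomorphism is a multiple of a cyclic isogeny of degree $m$.

Gonality at most $2$ forces $m\le71$ [Og]. So some $a\in\mathfrak o$ of norm $m\le71$ is congruent to a multiple of $\phi$, contrary to our choice. By Theorem D, $X'$ is irrational. ∎
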